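\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref,cite}

\newtheorem{mydef}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Random Brickwork Circuits of Logarithmic Depth Achieve\\ the Coherent Information in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-12mm}
\begin{abstract}
We study quantum codes whose encoder is a brickwork circuit of independent random two-qubit gates on a $d$-dimensional lattice of $n$ qubits. We prove that depth $O(\log n)$ suffices for vanishing error. This holds for every $d$, every memoryless qubit noise, and every rate below the coherent information of the maximally mixed input. In particular, these codes achieve the capacity of the erasure channel, as conjectured by Gullans, Krastanov, Huse, Jiang and Flammia, and the hashing bound of every Pauli channel. For Clifford gates the order $\log n$ is optimal. The proof is based on a decoupling theorem for shallow circuits, obtained by interpolating vector-valued $L_p$-norms one block at a time, and on an exponential moment bound for the biased voter model.
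\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

In this paper we analyze the following random code. Place $n=L^d$ qubits on a $d$-dimensional torus. Let an evenly spread subset of them carry the logical information, and prepare the others in the state $\ket 0$. Apply a brickwork circuit $U$ of $T$ rounds, each of which puts an independent Haar or Clifford gate on every edge, and then send every qubit through a channel $\cN$. Let $F(U)$ be the entanglement fidelity of the best decoder, and let $I_c(\cN)$ be the coherent information of $\cN$ at the maximally mixed input. We show that at every rate below $I_c(\cN)$,
\begin{align}\label{eq:main}
\E_U\big[1-F(U)\big]\leq C\,n\,e^{-c\min\{T,L\}},
\end{align}
where $C,c>0$ do not depend on $L$ or $T$. So depth $O(\log n)$ is enough.

That a Haar random encoder achieves $I_c(\cN)$ is a standard consequence of decoupling~\cite{HHWY}. Our motivation is the question of how shallow a generic local circuit can be and still do the same. Brown and Fawzi~\cite{BF} proved a decoupling theorem at depth $O(\log^3 n)$ when any two qubits may interact. Gullans et al.~\cite{GKHJF} gave numerical and statistical-mechanical evidence that depth $O(\log n)$ is necessary and sufficient, on a lattice of any dimension, at any fixed distance below the capacity of the erasure channel. Darmawan et al.~\cite{DNTY} found numerically that one-dimensional circuits of logarithmic depth also come close to the hashing bound for Pauli noise. Inequality~\eqref{eq:main} proves the sufficiency in both predictions, and extends it to arbitrary qubit channels.

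The closest rigorous results are one-dimensional. Liu, Du, Liu and Ma~\cite{LDLM} obtained the hashing bound and the erasure capacity for circuits made of two layers of random Clifford unitaries, each unitary acting on $\Theta(\log n)$ qubits. Kroll and Helsen~\cite{KH} showed that one-dimensional brickwork Clifford circuits of logarithmic depth give good approximate codes. To our knowledge, the rate $I_c(\cN)$ for general noise had not been reached with brickwork circuits of logarithmic depth in any dimension, and for $d\geq 2$ even the erasure channel was open. One can of course reach $I_c(\cN)$ by encoding disjoint groups of $\Theta(\log n)$ qubits separately. The difficulty with a brickwork circuit is that it never scrambles such a group in isolation.

Our starting point is the approach to decoupling of Mojahedian, Beigi, Gohari, Yassaee and Aref~\cite{MBGYA}. They subtract from a random operation its mean, and treat the difference as a linear map between vector-valued $L_p$-spaces. This map is bounded for $p=1$ and small for $p=2$. Interpolation then gives a bound in terms of the R\'enyi entropy of any order $\alpha\in(1,2]$, and the von Neumann entropy appears as $\alpha\to1$. The method was developed further in~\cite{Dupuis}, and was applied to the Choi state of a channel in~\cite{CDG}. It cannot be used on a shallow circuit as it stands: the $L_2$-norm of the centered map is then at least $e^{-O(T)}$, while the $\alpha$-norm of its argument is exponential in $n$. We therefore interpolate separately on blocks of $\Theta(T)$ qubits. This replaces the Choi state of each block by a Hermitian operator whose $L_2$-norm is governed by the entropy of order $\alpha$, and whose marginals on all subsets of the block remain under control.

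What is left is an expectation over a biased voter model. The relation between second moments of random circuits and such a process is well known~\cite{NVH,DHB}. For $d=1$ it is usually exploited by following individual domain walls, but for $d\geq2$ the walls are surfaces, and we need a bound that holds all the way up to the threshold. This bound, Theorem~\ref{thm:voter}, is the main technical step. Its proof constructs a supermartingale, the minimum of a family of exponential functions, which loses a constant factor for each boundary edge in each round.

Section~\ref{sec:norms} collects the norm inequalities that we need. Section~\ref{sec:voter} is devoted to the voter model. The decoupling theorem is stated and proved in Section~\ref{sec:decoupling}. Section~\ref{sec:coding} derives~\eqref{eq:main} and shows that logarithmic depth is necessary.

\section{Vector-valued $L_p$-norms with a fixed weight}\label{sec:norms}

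All Hilbert spaces are finite dimensional, $\log$ is in base two, $\|\cdot\|_p$ is the Schatten norm, and $1/p+1/p'=1$. Let $J$ be a set of qubits, $\pi_J$ its maximally mixed state, and $E$ another system. For an operator $X$ on $JE$ and a positive definite $\sigma$ on $E$, not necessarily normalized, we put
$$\|X\|_{p,\sigma}=\Big\|(\pi_J\otimes\sigma)^{-\frac1{2p'}}\,X\,(\pi_J\otimes\sigma)^{-\frac1{2p'}}\Big\|_p .$$
For $p=1$ this is the trace norm. For $X\geq0$, its infimum over density matrices $\sigma$ is $2^{|J|/p'}$ times the vector-valued $(1,p)$-norm of~\cite{Pisier,MBGYA}. We keep $\sigma$ explicit, because a single weight will have to serve many marginals. These norms are multiplicative under tensor products of operators and of weights.

Let $\tau_{AE}$ be a state with $A$ a qubit. We always restrict $E$ to the support of $\tau_E$. The sandwiched conditional R\'enyi entropy that we use is
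$$H_\alpha(A|E)_\tau=1-\alpha'\log\|\tau\|_{\alpha,\tau_E}.$$
It is at most $1$, and it tends to $H(A|E)_\tau$ as $\alpha\to1$~\cite{MDSFT}.

Averaging an operator $\Delta\geq0$ on $JE$ over conjugation by the $4^{|J|}$ Pauli strings on $J$ shows that
\begin{align}\label{eq:pauli-dom}
\Delta\leq 4^{|J|}\,\pi_J\otimes\Delta_E .
\end{align}

\begin{lemma}\label{lem:norms}
Let $X$ be a Hermitian operator on $JE$.
\begin{itemize}
\item[{\rm(i)}] $\|X\|_1^2\leq \tr(\sigma)\,\|X\|_{2,\sigma}^2$.
\item[{\rm(ii)}] If $J'\subseteq J$ and $\sigma'\geq\sigma$, then $\|X_{J'E}\|_{2,\sigma'}\leq\|X\|_{2,\sigma}$.
\item[{\rm(iii)}] If $-\Delta\leq X\leq\Delta$ and $\Delta_E\leq t\sigma$, then $\|X\|_{2,\sigma}^2\leq4^{|J|}\,t\,\tr\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\omega=\pi_J\otimes\sigma$ and $\hat X=\omega^{-1/4}X\omega^{-1/4}$. Part (i) is H\"older's inequality applied to $X=\omega^{1/4}\hat X\omega^{1/4}$. For (ii), expand $X$ in Pauli strings $P$ on $J$. With $X_P=\tr_J(PX)$ we get
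$$\|X\|_{2,\sigma}^2=\sum_P\tr\big(X_P\sigma^{-1/2}X_P\sigma^{-1/2}\big).$$
Tracing out qubits deletes some of these non-negative terms, and $\sigma'^{-1/2}\leq\sigma^{-1/2}$ by operator monotonicity. For (iii), we have $\tr\hat X^2\leq\tr\hat\Delta^2$ because $\tr[(\hat\Delta-\hat X)(\hat\Delta+\hat X)]\geq0$. By~\eqref{eq:pauli-dom}, $\hat\Delta\leq4^{|J|}t\,\omega^{1/2}$. Hence $\tr\hat\Delta^2\leq 4^{|J|}t\,\tr(\hat\Delta\omega^{1/2})=4^{|J|}t\,\tr\Delta$.
\end{proof}

The next lemma is the form in which we interpolate between $p=1$ and $p=2$. It uses the analytic family from the proof of the Riesz--Thorin theorem, but keeps the two boundary contributions apart, as in the usual comparison of complex and real interpolation~\cite{BL}.

\begin{lemma}\label{lem:split}
Let $X\geq0$ be nonzero, $1<\alpha<2$ and $\delta>0$. Then $X=X_0+X_1$, where $X_0,X_1$ are Hermitian and
$$\|X_0\|_1\leq\delta,\qquad \|X_1\|_{2,\sigma}^2\leq\delta^{2-\alpha'}\,\|X\|_{\alpha,\sigma}^{\alpha'} .$$
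\end{lemma}

\begin{proof}
Let $\omega=\pi_J\otimes\sigma$, $Y=\omega^{-1/(2\alpha')}X\omega^{-1/(2\alpha')}$, $q=\tr Y^\alpha$ and $\theta=2/\alpha'\in(0,1)$. On the strip $0\leq\operatorname{Re}z\leq1$ define
$$f(z)=\omega^{z/4}\,Y^{\alpha(1-z/2)}\,\omega^{z/4},$$
with powers of $Y$ taken on its support. Then $f(\theta)=X$ and $f(\bar z)=f(z)^\dagger$. For real $y$ we have $\|f(iy)\|_1=q$ and $\|f(1+iy)\|_{2,\sigma}=q^{1/2}$.

Choose $t>0$ with $t^\theta=q/\delta$. Apply the Poisson formula~\eqref{eq:poisson} of Appendix~\ref{app:interp} to $t^{z-\theta}f(z)$, and let $X_j$ be the integral over the line $\operatorname{Re}z=j$. Both are Hermitian by the symmetry of the measures. Moreover $\|X_0\|_1\leq t^{-\theta}q=\delta$, and
$$\|X_1\|_{2,\sigma}^2\leq t^{2(1-\theta)}q=(q/\delta)^{\alpha'-2}q=\delta^{2-\alpha'}q^{\alpha'-1}.$$
Finally $q^{\alpha'-1}=\|X\|_{\alpha,\sigma}^{\alpha'}$, since $\alpha(\alpha'-1)=\alpha'$.
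\end{proof}

\section{The biased voter model}\label{sec:voter}

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\geq4$ even, and let $n=L^d$. We write $\dist$ for the graph distance. For $J\subseteq\Lambda$, we write $\partial J$ for the set of edges with exactly one endpoint in $J$. The edges in each direction split into two perfect matchings, called \emph{layers}. A \emph{round} runs through the $2d$ layers in a fixed order, so it visits every edge once.

Fix a set $K\subseteq\Lambda$ of logical sites. We say that $K$ is \emph{$(R,w)$-spread} if every cube of side $w$ contains at most $Rw^d$ sites of $K$. We assume this throughout the section, with $w\leq L$.

\begin{mydef}\label{def:voter}
The \emph{biased voter model} is the following random subset of $\Lambda$. The initial set $\gamma_0$ contains $K$, and contains each other site independently with probability $1/3$. A visit to an edge is \emph{active} if exactly one endpoint belongs to the current set. At an active visit, both endpoints are put in the set with probability $1/5$, and both are left out with probability $4/5$. Other visits change nothing. The set after $t$ rounds is denoted by $\gamma_t$.
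\end{mydef}

Equivalently, at each visit an independent coin decides whether both endpoints take the OR (probability $1/5$) or the AND (probability $4/5$) of their indicators. Using the same coins couples the processes started from all initial sets, and this coupling preserves inclusion. In one round, influence travels at most $2$ steps in each coordinate.

\subsection{Exponential supermartingales}

For a function $g$ on $\Lambda$ we write $g(J)=\sum_{i\in J}g(i)$.

\begin{lemma}\label{lem:drift}
For every $0<\eta<1/2$ there are $\lambda>0$ and $0<c_1\leq\eta$, depending only on $\eta$ and $d$, with the following property. Let $g:\Lambda\to[0,1-\eta]$ satisfy $g(j)\leq e^\lambda g(i)$ for all neighbors $i,j$. Then $4^{g(\gamma_t)}$ is a supermartingale, for any initial set. If in addition $g\geq\eta$, then
$$\E\big[4^{g(\gamma_{t+1})}\,\big|\,\gamma_t\big]\leq e^{-c_1|\partial\gamma_t|}\,4^{g(\gamma_t)} .$$
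\end{lemma}

\begin{proof}
The function $\varphi(u)=\log_4\big((4+4^u)/5\big)$ is strictly convex, with $\varphi(0)=0$ and $\varphi(2)=1$. So there is $\vartheta<1/2$ such that $\varphi(u)\leq\vartheta u$ on $[0,2-2\eta]$. Choose $\lambda>0$ such that $c_0:=1-\vartheta(1+e^\lambda)>0$. Consider an active visit to $\{i,j\}$, where $i$ is the endpoint in the set. In expectation it multiplies $4^{g(\gamma)}$ by
$$4^{\varphi(g(i)+g(j))-g(i)}\leq4^{-c_0g(i)} .$$
This proves the first claim.

If $g\geq\eta$, the same bound shows that $4^{g(\gamma)+c_0\eta N}$ is a supermartingale along the visits of a round, where $N$ counts the active visits so far. Take an edge in $\partial\gamma_t$. Either its visit in the next round is active, or one of its endpoints was changed by an earlier active visit of that round. Each edge meets fewer than $4d$ edges, itself included. So at the end of the round we always have $N\geq|\partial\gamma_t|/(4d)$, and we can take $c_1=c_0\eta\ln4/(4d)$.
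\end{proof}

The next bound holds uniformly in time. Its volume term has the sharp coefficient $(1-R)/2$, up to $\eta$.

\begin{lemma}\label{lem:volume}
For every $0<\eta<1/2$ there is $C_1=C_1(d,w,\eta)$ such that for all $t\geq0$ and $J\subseteq\Lambda$,
$$\Pr[\gamma_t\supseteq J]\leq4^{-\left(\frac{1-R}2-\eta\right)|J|+C_1|\partial J|} .$$
\end{lemma}

\begin{proof}
Assume $J\neq\emptyset$, and let $g(i)=(1-\eta)e^{-\lambda\dist(i,J)}$. By Lemma~\ref{lem:drift} and Markov's inequality,
$$\Pr[\gamma_t\supseteq J]\leq4^{-(1-\eta)|J|}\,\E\,4^{g(\gamma_0)} .$$
The expectation is a product over sites. A site of $J\cap K$ contributes at most $4$, a site of $J\setminus K$ at most $2/3+4/3=2$, and a site $i\notin J$ at most $4^{g(i)}$. Thus
$$\E\,4^{g(\gamma_0)}\leq2^{|J|+|J\cap K|}\,4^{g(\Lambda\setminus J)} .$$
For $i\notin J$, a nearest point of $J$ is an endpoint of an edge of $\partial J$. Therefore $g(\Lambda\setminus J)\leq|\partial J|\sum_{x\in\mathbb Z^d}e^{-\lambda\|x\|_1}$.

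Next, $w^d|J\cap K|=\sum_W|J\cap K\cap W|$, where $W$ runs over all cubes of side $w$. A cube contained in $J$ contributes at most $R|J\cap W|$. Any other cube that meets $J$ contains an edge of $\partial J$. There are at most $w^d|\partial J|$ such cubes, and each contributes at most $w^d$. Hence $|J\cap K|\leq R|J|+w^d|\partial J|$, and the lemma follows.
\end{proof}

\subsection{An exponential moment}

A \emph{partition at scale $\ell$}, for an integer $\ell\leq L$, is obtained by cutting $\mathbb Z/L\mathbb Z$ into intervals with lengths in $[\ell,2\ell)$ and taking their $d$-fold products. Given such a partition into \emph{blocks} $B$, and parameters $a,\eta$, define
\begin{align}\label{eq:Psi}
\Psi(J)=\prod_B\min\Big\{4^{(1-2\eta)|J\cap B|},\ 4^{a|B|}\Big\} .
\end{align}
This is the weight that interpolation will produce. Neither entry of the minimum would suffice alone: the first is too large on full blocks, and the second on blocks that are nearly empty.

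\begin{theorem}\label{thm:voter}
Let $a\geq0$ and $\eta>0$ satisfy $a+4\eta\leq(1-R)/2$. There are $\epsilon\in(0,1)$ and $c,T_0>0$, depending only on $d,w,\eta$, such that the following holds. If $T_*=\min\{T,L\}\geq T_0$ and the blocks form a partition at scale $\ell=\lceil\epsilon T_*^{1/d}\rceil$, then
$$\E\big[\Psi(\gamma_T)\,\one\{\gamma_T\neq\emptyset\}\big]\leq2\Big(\big(1+e^{-cT_*}\big)^n-1\Big).$$
\end{theorem}

Before proving this theorem we dominate $\Psi$ by a supermartingale. Let $\lambda$ and $c_1$ be as in Lemma~\ref{lem:drift}. For a union of blocks $S\subseteq\Lambda$ put
$$g_S(i)=\max\Big\{\eta,\ (1-2\eta)e^{-\lambda\dist(i,\Lambda\setminus S)}\Big\},$$
with $g_\Lambda=\eta$. Note that $\eta\leq1/8$, so $g_S=1-2\eta$ outside $S$. For $0\leq u\leq\eta$ define
$$\Phi_u(J)=\min_S\,4^{a|S|+g_S(J)+u|J|},$$
where $|S|$ is the number of sites in $S$.

\begin{lemma}\label{lem:majorant}
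For $0\leq u\leq\eta$ we have:
\begin{itemize}
\item[{\rm(i)}] $\Psi(J)\leq\Phi_u(J)\leq4^{|J|}$.
\item[{\rm(ii)}] $\E[\Phi_u(\gamma_{t+1})\,|\,\gamma_t]\leq e^{-c_1|\partial\gamma_t|}\,\Phi_u(\gamma_t)$.
\item[{\rm(iii)}] There is $\ell_0=\ell_0(d,\eta)$ such that $\Phi_u(J)\leq4^{(a+3\eta)|J|+4\ell|\partial J|}$ whenever $\ell\geq\ell_0$.
\end{itemize}
\end{lemma}

\begin{proof}
For the lower bound in (i), use the second entry of~\eqref{eq:Psi} on the blocks of $S$ and the first entry on the others. For the upper bound take $S=\emptyset$. For (ii), fix an $S$ that attains the minimum at $\gamma_t$. The function $g_S+u$ takes values in $[\eta,1-\eta]$, and its ratio on neighbors is at most $e^\lambda$, so Lemma~\ref{lem:drift} applies.

For (iii), let $S$ be the union of the blocks $B$ with $|J\cap B|>|B|/2$. If $i\in S$ and $g_S(i)>\eta$, then $i$ is within distance $r=\lambda^{-1}\ln(1/\eta)$ of the outside of its block. Such sites make up at most a fraction $2dr/\ell$ of each block, which is at most $\eta$ when $\ell\geq\ell_0:=2dr/\eta$. Thus $g_S(J)\leq\eta|J|+\eta|S|+|J\setminus S|$. Since $|S|\leq|J|+|S\setminus J|$ and $a+\eta\leq1$, we obtain
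$$a|S|+g_S(J)+u|J|\leq(a+3\eta)|J|+|S\setminus J|+|J\setminus S| .$$
The last two terms add up to $\sum_B\min\{|J\cap B|,|B\setminus J|\}$.

To bound this sum, join each ordered pair of sites of $B$ by the path inside $B$ that corrects the coordinates one after another. An edge lies on at most $2\ell|B|$ of these paths, and every path from $J\cap B$ to $B\setminus J$ uses an edge of $\partial J$. If $m_B$ is the number of edges of $\partial J$ inside $B$, it follows that
$$\min\{|J\cap B|,|B\setminus J|\}\leq\frac{2\,|J\cap B|\,|B\setminus J|}{|B|}\leq4\ell\,m_B .$$
Summing over the blocks gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:voter}]
The law of the initial set will be used only through Lemma~\ref{lem:volume}, which holds at all times. So by moving the origin of time to $T-T_*$ we may assume that $T=T_*\leq L$.

We first localize the problem. Take a second partition of $\Lambda$, at scale $T$, and call its members \emph{cells}. For a cell $Q$, let $Q^+$ be the set of sites within $\ell_\infty$-distance $2T$ of $Q$. Each $Q^+$ is connected and has at least $T$ sites, and every site lies in at most $6^d$ of the sets $Q^+$.

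Fix a nonempty family $\cQ$ of cells. Let $\xi_t$ be the process started from $\gamma_0\cap\bigcup_{Q\in\cQ}Q^+$ and driven by the same coins as $\gamma_t$. Then $\xi_t\subseteq\gamma_t$, so Lemma~\ref{lem:volume} also holds for $\xi_t$. By the finite speed of influence, $\xi_T$ and $\gamma_T$ agree on the cells of $\cQ$. For the same reason, all $\xi_t$ with $t\leq T$ lie in a fixed set $\Omega$ with $|\Omega|\leq(10T)^d|\cQ|$. Let $\mathcal G$ be the event that $\xi_T$ meets every cell of $\cQ$. If the cells met by $\gamma_T$ are exactly those of $\cQ$, then $\mathcal G$ occurs and $\xi_T=\gamma_T$. We will show that
\begin{align}\label{eq:goal}
\E\big[\Phi_0(\xi_T)\one_{\mathcal G}\big]\leq2e^{-cT|\cQ|} .
\end{align}
The theorem then follows from Lemma~\ref{lem:majorant}(i) by summing over $\cQ$, as there are at most $n$ cells.

Let $t_0=\lfloor T/2\rfloor$ and $Z_t=\E\,\Phi_\eta(\xi_t)$. The first $t_0$ rounds are used to bring $Z_t$ down from $Z_0\leq4^{|\Omega|}$. For $0<s<1$, Lemma~\ref{lem:majorant}(ii) and H\"older's inequality give
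$$Z_{t+1}\leq\E\Big[\Phi_\eta(\xi_t)e^{-c_1|\partial\xi_t|}\Big]\leq Z_t^{1-s}\,\Big(\E\Big[\Phi_\eta(\xi_t)e^{-c_1|\partial\xi_t|/s}\Big]\Big)^{s} .$$
Take $T_0$ large enough that $\ell\geq\ell_0$. Since $a+3\eta\leq(1-R)/2-\eta$, the volume term of Lemma~\ref{lem:volume} cancels that of Lemma~\ref{lem:majorant}(iii). So
$$\Pr[\xi_t=J]\,\Phi_\eta(J)\leq e^{C_2\ell|\partial J|},\qquad C_2=(C_1+4)\ln4 .$$
We choose $s=c_1/((C_2+1)\ell)$. A set is determined by its edge boundary up to complementation, and at most $2d|\Omega|$ edges meet $\Omega$. Therefore
$$\E\Big[\Phi_\eta(\xi_t)e^{-c_1|\partial\xi_t|/s}\Big]\leq\sum_{J\subseteq\Omega}e^{-\ell|\partial J|}\leq2\big(1+e^{-\ell}\big)^{2d|\Omega|} .$$
Iterating the resulting recursion for $\ln Z_t$ yields
\begin{align}\label{eq:first-half}
\ln Z_{t_0}\leq\ln2+(10T)^d\,|\cQ|\,\Big(e^{-st_0}\ln4+2d\,e^{-\ell}\Big).
\end{align}

The remaining rounds provide the exponential decay. Let $u_t=\eta(T-t)/T$ and $M_t=\Phi_{u_t}(\xi_t)$. By Lemma~\ref{lem:majorant}(ii) and $c_1\leq\eta$,
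$$\E[M_{t+1}\,|\,\xi_t]\leq e^{-c_1|\partial\xi_t|}\,4^{-\eta|\xi_t|/T}M_t\leq e^{-c_1D_t}M_t,\qquad D_t:=|\partial\xi_t|+|\xi_t|/T .$$
Consequently,
$$\E\Big[M_T\exp\Big(c_1\sum_{t=t_0}^{T-1}D_t\Big)\Big]\leq\E M_{t_0}\leq Z_{t_0}.$$
On the event $\mathcal G$, the set $\xi_t$ meets $Q^+$ for every $Q\in\cQ$ and every $t\leq T$. Then either $Q^+$ contains an edge of $\partial\xi_t$, or $Q^+\subseteq\xi_t$ and so $|\xi_t\cap Q^+|\geq T$. It follows that $D_t\geq6^{-d}|\cQ|$ on $\mathcal G$. With $c_2=c_1/(2\cdot6^d)$ we obtain
\begin{align}\label{eq:second-half}
\E\big[\Phi_0(\xi_T)\one_{\mathcal G}\big]\leq e^{-c_2T|\cQ|}\,Z_{t_0} .
\end{align}

It remains to choose $\epsilon$, on which $c_2$ does not depend. For large $T$ we have $\ell\leq2\epsilon T^{1/d}$, and hence $st_0\geq c_3T^{1-1/d}/\epsilon$ with $c_3>0$ independent of $\epsilon$. We claim that for a suitable $\epsilon$ and all large $T$,
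$$(10T)^d\Big(e^{-c_3T^{1-1/d}/\epsilon}\ln4+2d\,e^{-\epsilon T^{1/d}}\Big)\leq\frac{c_2T}2 .$$
If $d\geq2$, the left side tends to zero for any fixed $\epsilon$. If $d=1$, it suffices to take $\epsilon$ with $10\,e^{-c_3/\epsilon}\ln4\leq c_2/4$. Now~\eqref{eq:first-half} and~\eqref{eq:second-half} give~\eqref{eq:goal} with $c=c_2/2$.
\end{proof}

\section{A decoupling theorem}\label{sec:decoupling}

A \emph{random brickwork circuit} $U$ of $T\geq1$ rounds applies an independent two-qubit gate at every visit to an edge, so its depth is $2dT$. The gates may be drawn from any unitary $2$-design, for example the Haar measure or the uniform distribution on the Clifford group. Let $k=|K|$, and let
$$V=U\big(I_K\otimes\ket0_{\Lambda\setminus K}\big)$$
be the encoding isometry. For an operator $X$ on $\Lambda E$ we define the centered map
\begin{align}\label{eq:Xi}
\Xi_U(X)=2^{n-k}\,V^{\top}X\,\overline V-\pi_K\otimes X_E .
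\end{align}
Here $V^\top$ and $\overline V$ are the transpose and the complex conjugate in the computational basis. When $X$ is the Choi state of a channel from $\Lambda$ to $E$, the first term is the Choi state of that channel preceded by the encoder.

\begin{theorem}\label{thm:decoupling}
Let $1<\alpha<2$ and $0\leq R<R_0\leq1$, and let $K$ be $(R,w)$-spread. For each $i\in\Lambda$ let $\tau_i$ be a state of the qubit $A_i$ at site $i$ and a system $E_i$, with $H_\alpha(A_i|E_i)_{\tau_i}\geq R_0$. Then
$$\E_U\Big\|\Xi_U\Big(\bigotimes_{i\in\Lambda}\tau_i\Big)\Big\|_1\leq C\,n\,e^{-c\min\{T,L\}},$$
where $C,c>0$ depend only on $d$, $w$, $\alpha$ and $R_0-R$.
\end{theorem}

The proof needs two lemmas. The first gives the bounds on $\Xi_U$ at the endpoints $p=1$ and $p=2$. Its second part is the usual second moment calculation~\cite{NVH,DHB}, which we include to fix the normalization.

\begin{lemma}\label{lem:endpoints}
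For every Hermitian $X$ on $\Lambda E$ and every $\sigma>0$ on $E$ we have
\begin{itemize}
\item[{\rm(i)}] $\E_U\|\Xi_U(X)\|_1\leq2\|X\|_1$,
\item[{\rm(ii)}] $\E_U\|\Xi_U(X)\|_{2,\sigma}^2\leq\E\big[\|X_{\gamma_TE}\|_{2,\sigma}^2\,\one\{\gamma_T\neq\emptyset\}\big]$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\Theta_U(X)$ for the first term of~\eqref{eq:Xi}. The map $\Theta_U$ is positive, and averaging over the first layer gives $\E_U\Theta_U(X)=\pi_K\otimes X_E$. Splitting $X$ into its positive and negative parts proves (i).

For (ii), conjugation by $\sigma^{-1/4}$ commutes with $\Xi_U$ and with tracing out qubits, so we may take $\sigma=I_E$. Let $\mathsf F_i$ and $\mathsf F_E$ swap two copies of qubit $i$ and of $E$, respectively. Put $G_i=2\mathsf F_i$ and $G_J=\prod_{i\in J}G_i$. Then
\begin{align*}
\|X_{JE}\|_{2,I}^2&=\tr\big[X^{\otimes2}(G_J\otimes\mathsf F_E)\big],\\
\|\Theta_U(X)\|_{2,I}^2&=\tr\Big[X^{\otimes2}\Big(\overline U^{\otimes2}\,O\,(U^\top)^{\otimes2}\otimes\mathsf F_E\Big)\Big],\qquad O=G_K\otimes\bigotimes_{i\notin K}4\ket{00}\bra{00}_i .
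\end{align*}
The average over the first layer is unchanged if we first twirl each site by a Haar random one-qubit unitary. This turns $4\ket{00}\bra{00}_i$ into $\frac23I+\frac13G_i$, so it turns $O$ into $\E\,G_{\gamma_0}$.

The twirl by a gate on $\{i,j\}$ fixes $I$ and $G_iG_j$, and sends each of $G_i,G_j$ to a combination $xI+yG_iG_j$. It preserves the traces against $I$ and against $\mathsf F_i\mathsf F_j$, which gives $x+y=1$ and $4x+64y=16$. So $x=4/5$ and $y=1/5$. These are the transitions of Definition~\ref{def:voter}. Hence
$$\E_U\|\Theta_U(X)\|_{2,I}^2=\E\|X_{\gamma_TE}\|_{2,I}^2 .$$
Since $\Xi_U(X)$ is $\Theta_U(X)$ minus its mean, its second moment is smaller by $\|X_E\|_{2,I}^2$. This is at least the contribution of the event $\gamma_T=\emptyset$.
\end{proof}

The second lemma applies interpolation to one block. It plays the role of the asymptotic equipartition property~\cite{TCR}. As in~\cite{RT}, the approximating operator need not be positive, which is harmless because $\Xi_U$ is linear. From now on we set
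\begin{align}\label{eq:parameters}
\eta=\frac{R_0-R}{16\alpha'},\qquad a=\frac{2-R_0-R}4 .
\end{align}
Since $(1-R)/2-a=(R_0-R)/4\geq4\eta$, these parameters are allowed in Theorem~\ref{thm:voter}.

\begin{lemma}\label{lem:block}
In the setting of Theorem~\ref{thm:decoupling}, let $B\subseteq\Lambda$, $\tau_B=\bigotimes_{i\in B}\tau_i$ and $\delta=2^{-8\eta|B|}$. There are a Hermitian operator $X^B$ on $BE_B$ and a weight $\sigma^B>0$ on $E_B=\bigotimes_{i\in B}E_i$ such that $\|\tau_B-X^B\|_1\leq\delta$, $\tr\sigma^B\leq1+\sqrt\delta$, and for all $J\subseteq B$,
$$\big\|X^B_{JE_B}\big\|_{2,\sigma^B}^2\leq\big(1+\sqrt\delta\big)^2\min\Big\{4^{(1-2\eta)|J|},\ 4^{a|B|}\Big\} .$$
\end{lemma}

\begin{proof}
Let $\sigma_i$ be the marginal of $\tau_i$ on $E_i$, and let $\sigma=\bigotimes_{i\in B}\sigma_i$. By assumption $\|\tau_B\|_{\alpha,\sigma}^{\alpha'}\leq2^{(1-R_0)|B|}$. Write $\tau_B=X_0+X_1$ as in Lemma~\ref{lem:split}, and put
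$$X^B=X_1,\qquad\Delta=|X_0|,\qquad\sigma^B=\sigma+\delta^{-1/2}\Delta_{E_B} .$$
The first two claims are immediate. By Lemma~\ref{lem:norms}(ii), for every $J\subseteq B$,
$$\big\|X^B_{JE_B}\big\|_{2,\sigma^B}^2\leq\|X_1\|_{2,\sigma}^2\leq2^{8\eta\alpha'|B|}\,2^{(1-R_0)|B|}=4^{a|B|} .$$

For the other entry of the minimum we write $X^B=\tau_B-X_0$ and bound the two terms separately. By~\eqref{eq:pauli-dom} we have $\|\tau_i\|_{\infty,\sigma_i}\leq4$. The Riesz--Thorin inequality~\eqref{eq:logconvex} then gives
$$\|\tau_i\|_{2,\sigma_i}^2\leq2^{(\alpha-1)(1-R_0)}\,4^{2-\alpha}\leq4^{1-(\alpha-1)/2}\leq4^{1-2\eta} .$$
A site of $B\setminus J$ contributes $\|\sigma_i\|_{2,\sigma_i}=1$. Using Lemma~\ref{lem:norms}(ii) again, we get
$$\big\|(\tau_B)_{JE_B}\big\|_{2,\sigma^B}\leq2^{(1-2\eta)|J|} .$$
Next, $\pm(X_0)_{JE_B}\leq\Delta_{JE_B}$ and $\Delta_{E_B}\leq\sqrt\delta\,\sigma^B$. So by Lemma~\ref{lem:norms}(iii),
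$$\big\|(X_0)_{JE_B}\big\|_{2,\sigma^B}\leq2^{|J|}\delta^{3/4}\leq\sqrt\delta\;2^{(1-2\eta)|J|},$$
where we used $\delta^{1/4}\leq2^{-2\eta|J|}$. The triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decoupling}]
The left side is at most $2$. So by enlarging $C$ we may assume that $T_*=\min\{T,L\}\geq\max\{T_0,w\}$. Take the partition into blocks given by Theorem~\ref{thm:voter} for the parameters~\eqref{eq:parameters}. Apply Lemma~\ref{lem:block} to every block, and put
$$\tau=\bigotimes_i\tau_i,\qquad X=\bigotimes_BX^B,\qquad\sigma=\bigotimes_B\sigma^B .$$
Every block has at least $\epsilon^dT_*$ sites. Let $c'>0$ be the smaller of $4\eta\epsilon^d\ln2$ and the constant $c$ of Theorem~\ref{thm:voter}, and let $\zeta=e^{-c'T_*}$. Then $\sqrt\delta\leq\zeta$ for every block. We may assume that $n\zeta\leq1$, since otherwise the claim is trivial. Then $(1+\zeta)^n\leq e$ and $(1+\zeta)^n-1\leq2n\zeta$.

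Expanding the tensor product gives $\|\tau-X\|_1\leq(1+\zeta)^n-1$. So by Lemma~\ref{lem:endpoints}(i),
$$\E_U\|\Xi_U(\tau-X)\|_1\leq4n\zeta .$$
By multiplicativity, $\tr\sigma\leq e$ and $\|X_{JE}\|_{2,\sigma}^2\leq e^2\,\Psi(J)$ for all $J\subseteq\Lambda$. Using Lemma~\ref{lem:norms}(i), Lemma~\ref{lem:endpoints}(ii) and Theorem~\ref{thm:voter} in turn, we find
$$\big(\E_U\|\Xi_U(X)\|_1\big)^2\leq e^3\,\E\big[\Psi(\gamma_T)\one\{\gamma_T\neq\emptyset\}\big]\leq4e^3n\zeta .$$
Adding the two estimates proves the theorem with $c=c'/2$.
\end{proof}

\section{Applications in quantum coding}\label{sec:coding}

Let $\cN$ be a channel with qubit input, and let $\tau_{AE}$ be the Choi state of a complementary channel. Then $I_c(\cN)=H(A|E)_\tau$. We denote by $F(U)$ the maximum, over decoding channels $\mathcal D$, of
$$\bra\phi\big(\mathcal I\otimes\mathcal D\circ\cN^{\otimes n}\big)\Big((I\otimes V)\ket\phi\bra\phi(I\otimes V^\dagger)\Big)\ket\phi,$$
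where $\ket\phi$ is the maximally entangled state of the $k$ logical qubits and a reference system.

\subsection{Achievable rates}

\begin{theorem}\label{thm:coding}
Let $d\geq1$ and $0\leq R<I_c(\cN)$, and let $K$ be $(R,w)$-spread. Then~\eqref{eq:main} holds with constants depending only on $d$, $w$, $R$ and $\cN$.

In particular, for every $0<r<I_c(\cN)$ and all large even $L$ there is a set $K$ with $k\geq rn$ for which a random brickwork circuit of depth $O(\log n)$ satisfies $\E_U[1-F(U)]\leq1/n$.
\end{theorem}

\begin{proof}
Choose $R_0$ strictly between $R$ and $I_c(\cN)$, and then $\alpha\in(1,2)$ with $H_\alpha(A|E)_\tau\geq R_0$. If $\ket{\phi_n}$ is maximally entangled on $n$ pairs of qubits, then
$$(I\otimes V)\ket\phi=2^{(n-k)/2}(V^\top\otimes I)\ket{\phi_n}.$$
So the joint state of the reference and the environment is $\rho=2^{n-k}V^\top\tau^{\otimes n}\overline V$, and
$$\Xi_U(\tau^{\otimes n})=\rho-\pi_K\otimes\tau_E^{\otimes n}.$$
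The receiver holds a purification of $\rho$. By Uhlmann's theorem and the Fuchs--van de Graaf inequality, as in~\cite{HHWY}, there is a decoder for which
$$F(U)\geq\Big(1-\tfrac12\big\|\Xi_U(\tau^{\otimes n})\big\|_1\Big)^2\geq1-\big\|\Xi_U(\tau^{\otimes n})\big\|_1 .$$
Now~\eqref{eq:main} follows from Theorem~\ref{thm:decoupling}.

For the last claim take $r<r_1<R<I_c(\cN)$. Let $K$ consist of the sites whose first coordinate is $\lfloor j/r_1\rfloor$ for some integer $0\leq j<\lfloor r_1L\rfloor$. A cyclic interval of length $w$ contains at most $r_1w+2$ of these values, so $K$ is $(R,w)$-spread for $w\geq2/(R-r_1)$. For large $L$ we have $k\geq rn$. It remains to take $T=\lceil c^{-1}\ln(Cn^2)\rceil$, which is less than $L$ for large $L$.
\end{proof}

\begin{corollary}
In every dimension, random brickwork circuits of depth $O(\log n)$ achieve every rate below
\begin{itemize}
\item[{\rm(a)}] the quantum capacity $1-2p$ of the erasure channel with erasure probability $p<1/2$;
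\item[{\rm(b)}] the hashing bound $1-H(p_I,p_X,p_Y,p_Z)$ of a Pauli channel. For Clifford gates, maximum likelihood decoding of the syndrome attains this rate.
\end{itemize}
\end{corollary}

\begin{proof}
The two expressions are the values of $I_c$ for these channels. For a stabilizer code under Pauli noise, the state of the reference and the output is block diagonal in the syndrome, and Bell diagonal in each block. On such a block, the fidelity of any decoder is a convex combination of the Bell weights. The largest weight is attained by correcting the most likely logical error. So $F(U)$ is the success probability of maximum likelihood decoding.
\end{proof}

The constants in Theorem~\ref{thm:coding} depend on the gap $I_c(\cN)-R$. Thus the theorem does not address the further predictions of~\cite{GKHJF} for gaps that shrink with $n$.

\subsection{Logarithmic depth is necessary}

As was argued in~\cite{GKHJF}, rare regions of the circuit rule out smaller depth. The following example gives a short proof for Clifford gates.

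\begin{example}{\rm
Let the gates be uniform in the two-qubit Clifford group, which has $11520$ elements up to phases. Suppose that $\cN$ is not perfectly reversible, so that the best entanglement fidelity $F_1$ of an unencoded qubit is less than $1$.

The torus is bipartite, so we can choose $\lceil k/2\rceil$ pairwise non-adjacent logical sites. Call such a site \emph{isolated} if all $2dT$ gates that touch it are the identity. These events are independent and have probability $p=11520^{-2dT}$. If $m$ sites are isolated, the state of the reference and the output has $m$ copies of the Choi state of $\cN$ as tensor factors. The optimal decoding fidelity is multiplicative over tensor factors, by the operational meaning and the additivity of the conditional min-entropy~\cite{KRS}. Hence $F(U)\leq F_1^m$, and
$$\E_UF(U)\leq\exp\Big(-\tfrac12(1-F_1)\,k\cdot11520^{-2dT}\Big).$$
At any positive rate, vanishing error therefore requires $T=\Omega(\log n)$.
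}\end{example}

\appendix

\section{Two facts from interpolation theory}\label{app:interp}

The first fact is the Poisson formula for a strip; see~\cite[Section 4.3]{BL}. For $0<\theta<1$ there are positive measures $\mu_0,\mu_1$ on $\mathbb R$, invariant under $y\mapsto-y$ and of total masses $1-\theta$ and $\theta$, with the following property. If a matrix-valued function $f$ is bounded and continuous on $0\leq\operatorname{Re}z\leq1$ and holomorphic inside, then
\begin{align}\label{eq:poisson}
f(\theta)=\int f(iy)\,d\mu_0(y)+\int f(1+iy)\,d\mu_1(y) .
\end{align}

The second fact is a consequence of the Riesz--Thorin theorem for weighted Schatten norms~\cite{Beigi}. For fixed $X$ and $\sigma$, the quantity $\log\|X\|_{p,\sigma}$ is a convex function of $1/p\in[0,1]$. For $1<\alpha<2$, interpolating between $p=\alpha$ and $p=\infty$ gives
\begin{align}\label{eq:logconvex}
\|X\|_{2,\sigma}^2\leq\|X\|_{\alpha,\sigma}^{\alpha}\,\|X\|_{\infty,\sigma}^{2-\alpha} .
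\end{align}

\end{document}
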